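\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{q}[thm]{Question}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{exple}{Example}
\newtheorem*{rmks}{Remarks}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\renewcommand{\phi}{\varphi}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ot}{\otimes}

\title{Capacity-preserving homeomorphisms need not preserve volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every sufficiently large $n$ there is a compactly supported homeomorphism of $\R^{2n}$ that preserves a normalized symplectic capacity of every open set and maps a null set onto a set of positive volume. It also preserves Viterbo's capacity. In these dimensions this gives a negative answer to a question recorded by McDuff and Salamon. It also shows that a capacity-preserving homeomorphism need not be a $C^0$-limit of symplectic or anti-symplectic maps.

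The homeomorphism is smooth and symplectic away from a compact set of dimension one. By Stokes' theorem for helicity, this dimension cannot be lowered.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

This article compares two measurements that a homeomorphism of $\R^{2n}$ may preserve, symplectic capacity and volume. We begin with the notions that enter the statements. We equip $\R^{2n}=\C^n$ with the standard symplectic form $\omega$ and write $|A|$ for the Lebesgue measure of a set $A$. Hamiltonian vector fields are defined by $\iota_{X_H}\omega=-dH$, and $\psi_H^t$ is the flow of $X_H$.

\begin{defi}[normalized capacity]
A \emph{normalized capacity} assigns a number in $[0,\infty]$ to every symplectic manifold of dimension $2n$. It is monotone under symplectic embeddings, homogeneous of degree one in the symplectic form, and equal to $1$ on the unit ball $B^{2n}$ and on the cylinder $B^2\times\C^{n-1}$.
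\end{defi}

\begin{exple}[stabilized width]
The Gromov width $w(M)$ is the supremum of all $a$ for which $(B^{\dim M},a\omega)$ embeds symplectically into $M$. We define
\[\overline w(M):=w(M\times\C).\]
Both $w$ and $\overline w$ are normalized capacities, by the non-squeezing theorem \cite{Gro85}.
\end{exple}

\begin{exple}[Viterbo's capacity]
Viterbo \cite[Section 4]{Vit92} associated a number $c_+(\psi)\ge0$ with every compactly supported Hamiltonian diffeomorphism $\psi$ of $\R^{2n}$. We write $c_+(H):=c_+(\psi^1_H)$. This invariant has the following properties.
\begin{enumerate}[label=(V\arabic*)]
\item\label{V1} It is monotone in $H$, and $|c_+(H)-c_+(K)|\le\sup|H-K|$.
\item\label{V2} It is conjugation invariant, and $c_+(\psi\psi')\le c_+(\psi)+c_+(\psi')$.
\item\label{V3} If $\psi_K^1$ displaces the support of $H$, then $c_+(H)\le2\sup|K|$.
\end{enumerate}
By \ref{V1} it extends to continuous functions with compact support. \emph{Viterbo's capacity} $c_V(U)$ of an open set $U\subseteq\R^{2n}$ is the supremum of $c_+(H)$ over all such functions supported in $U$. It is a capacity for subsets of $\R^{2n}$, monotone under ambient symplectomorphisms.
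\end{exple}

We say that a homeomorphism $\phi$ of $\R^{2n}$ \emph{preserves} a capacity $c$ if $c(\phi(U))=c(U)$ for every open set $U$. A diffeomorphism with this property is symplectic or anti-symplectic, see \cite{EH89} and \cite[Section 2.2]{HZ94}. Preservation of a capacity was therefore proposed as a definition of a symplectic homeomorphism. We address the following basic question about this definition.

\begin{q}[{\cite[Section 12.2]{MS98}}, compare {\cite[Section 2.2]{HZ94}}]\label{q:vol}
If a homeomorphism of $\R^{2n}$ preserves a capacity, does it preserve Lebesgue measure?
\end{q}

The answer is yes for $n=1$, where the capacity of a topological disc is determined by its area. It is yes for locally Lipschitz maps, by the result just quoted, in its pointwise form, and Rademacher's theorem. It is also yes for the Gromov width, see Proposition \ref{prop:sharp}. We are not aware of other answers.

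Today a symplectic homeomorphism usually means a $C^0$-limit of symplectomorphisms. Such a limit preserves both capacities and volume. In particular, the flexible examples of Buhovsky and Opshtein \cite{BO16} preserve volume. For other classes of maps, preservation of invariants is known while approximability is not. This is the case for the reductions of symplectic homeomorphisms of tori studied by Humili\`ere, Leclercq, and Seyfaddini \cite{HLS16}, which preserve spectral invariants. It is also the case for M\"uller's shape-preserving homeomorphisms \cite[Section 10]{Mul}.

\begin{defi}[stably symplectic]
Let $\pr:\R^{2n}\times\C\to\R^{2n}$ be the projection. A homeomorphism $\phi$ of $\R^{2n}$ is \emph{stably symplectic} if for every $\eps>0$ there is a symplectomorphism $\Phi$ of $\R^{2n}\times\C$ with $\sup|\pr\circ\Phi-\phi\circ\pr|<\eps$.
\end{defi}

Our main result is the following.

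\begin{thm}[capacity does not determine volume]\label{thm:main}
There is an $n_0$ such that for every $n\ge n_0$ there exists a compactly supported homeomorphism $\phi$ of $\R^{2n}$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item\label{m:vol} It maps a compact set of measure $0$ onto a set of measure $1$.
\item\label{m:stable} It is stably symplectic and preserves the normalized capacity $\overline w$.
\item\label{m:spec} It satisfies $c_+(H\circ\phi)=c_+(H)$ for every continuous function $H$ with compact support. In particular, it preserves $c_V$.
\item\label{m:smooth} It is a symplectic diffeomorphism on the complement of a compact set of topological dimension at most one.
\end{enumerate}
\end{thm}

Thus for $n\ge n_0$ the answer to Question \ref{q:vol} is no. This holds both for capacities of symplectic manifolds and for capacities of subsets of $\R^{2n}$.

\begin{rmks}[main result]
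\begin{itemize}
\item By \ref{m:vol}, the map $\phi$ is not a $C^0$-limit of symplectic or anti-symplectic maps. Hence the two definitions of a symplectic homeomorphism differ.
\item The product $\phi\times\id_\C$ is again stably symplectic and preserves $\overline w$. The example therefore survives if one stabilizes the definition to exclude anti-symplectic maps.
\item The number $n_0$ depends on the length of one relation among area-preserving diffeomorphisms of the disc. We have not computed it. Question \ref{q:vol} remains open for $2\le n<n_0$.
\end{itemize}
\end{rmks}

The next result shows two ways in which Theorem \ref{thm:main} is sharp. Its second part is well known.

\begin{prop}[criteria for preservation of volume]\label{prop:sharp}
Let $n\ge2$. A homeomorphism $\phi$ of $\R^{2n}$ preserves Lebesgue measure in each of the following cases.
\begin{enumerate}[label=(\roman*)]
\item\label{s:dim} It is a symplectic diffeomorphism on the complement of a closed, totally disconnected set.
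\item\label{s:w} It preserves the Gromov width $w$.
\end{enumerate}
\end{prop}

We now outline the proof of Theorem \ref{thm:main}. It has to get around the argument by which Guggisberg and Ziltener \cite{GZ22} showed that capacities recognize certain compact manifolds. That argument rests on Stokes' theorem for helicity (Lemma \ref{lem:stokes}): the restriction of $\omega$ to a closed hypersurface determines the enclosed volume, so a hole cannot change its size. This yields Proposition \ref{prop:sharp}\ref{s:dim}, and it constrains our example. Every sphere around the set that gains volume must be punctured by the singular set, and must acquire helicity at the punctures.

To arrange this, we deform the top face of a box into the graph of the Hamiltonian of a loop. This does not change the two-form on the boundary. By Stokes' theorem for helicity, a bulge of volume $v$ is then balanced by a dent of volume $v$. We prove that in high dimensions the dent can be moved into smaller and smaller cubes, at a summable cost in Hofer's metric (Proposition \ref{prop:conc}). In the limit the dent disappears into the punctures, and only the bulge remains. We do this for a nested family of boxes and join the punctures by thin tubes. The resulting singular set is too thin to be seen by $c_+$ or $\overline w$.

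The dimension enters through the key Lemma \ref{lem:key}. There we apply one relation among disc maps in many coordinates at once. The gain is proportional to the number of coordinates, while the loss does not depend on it.

Several tools are borrowed. The link between helicity and the Calabi invariant is due to Gambaudo and Ghys \cite{GG97}. Edtmair and Seyfaddini \cite{ES25} used it to prove topological invariance of helicity for nowhere vanishing vector fields in dimension three. Regions under graphs of Hamiltonians were used in Hofer geometry by Lalonde and McDuff \cite{LM95}. We also use Sikorav's commutator trick (\cite{Sik90}, see also \cite{BIP08}), Chekanov's isotopies of product tori \cite{Che96,CS16}, and Banyaga's simplicity theorem \cite{Ban78}. That stabilization creates flexibility goes back to Guth \cite{Gut08}, and Tokieda \cite{Tok97} studied the removal of curves without change of capacity.

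\subsection*{Organization of the article}
In Section \ref{sec:main} we deduce Theorem \ref{thm:main} from Proposition \ref{prop:conc}. Section \ref{sec:conc} reduces that proposition to the key lemma, which is proved in Section \ref{sec:key}. Section \ref{sec:sharp} contains the proof of Proposition \ref{prop:sharp}. Appendix \ref{app:tools} collects three elementary constructions, and Appendix \ref{app:hel} the facts about helicity that we use.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We set $m:=n-1$ and write points of $\R^{2n}=\C^m\times\R^2$ as $(z,t,s)$, or as $(y,s)$ with $y=(z,t)$. We call the $s$-direction vertical and denote the vertical translation by $b$ by $\tau_b$. A box is a product of intervals. The theorem follows from two lemmas.

\begin{lemma}[inflation]\label{lem:infl}
Let $n$ be sufficiently large. There exist a closed set $Y=Y_0\cup Y_1\subseteq\R^{2n}$ and an isotopy of homeomorphisms $(\phi^\la)_{\la\in[0,1]}$, with $\phi^0=\id$, such that the following holds.
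\begin{enumerate}[label=(\alph*)]
\item\label{i:a} The column $[0,1]^{2n-1}\times[0,\infty)$ contains $Y$ and the support of $\phi^\la$. On $\{s\ge1\}$, upward translations preserve $Y$ and commute with $\phi^\la$.
\item\label{i:b} On the complement of $Y$ the isotopy is smooth and symplectic.
\item\label{i:c} The set $Y_0$ is compact and totally disconnected, and $s(Y_0)\subseteq\R$ is a null set. The set $Y_1$ is a countable union of compact sets of dimension at most one, each contained in a smoothly embedded square.
\item\label{i:d} We have $|\phi^1(Y_0)|=1$.
\item\label{i:e} The map $\phi^1$ is stably symplectic.
\end{enumerate}
\end{lemma}

\begin{lemma}[invariance of $c_+$]\label{lem:spec}
If $n\ge5$, then \ref{i:a}, \ref{i:b}, and \ref{i:c} imply that $c_+(H\circ\phi^1)=c_+(H)$ for every continuous function $H$ with compact support.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
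We define $\phi:=\tau_b(\phi^1)^{-1}\tau_b^{-1}\phi^1$ for a large $b$. By \ref{i:a}, this map has compact support and agrees with $\phi^1$ on $Y_0$. Hence \ref{m:vol} follows from \ref{i:c} and \ref{i:d}. Statement \ref{m:spec} follows from Lemma \ref{lem:spec}. Statement \ref{m:smooth} follows from \ref{i:b}, \ref{i:c}, and the countable sum theorem of dimension theory.

By \ref{i:a}, the maps $(\phi^1)^{\pm1}$ are uniformly continuous. Inverting and composing the approximations from \ref{i:e}, we see that $\phi$ and $\phi^{-1}$ are stably symplectic. Let $U$ be open. A closed ball embedded in $U\times\C$ projects to a compact subset of $U$. A sufficiently good approximation $\Phi$ therefore maps it into $\phi(U)\times\C$. Thus $\overline w(U)\le\overline w(\phi(U))$. The same argument applies to $\phi^{-1}$. This proves \ref{m:stable} and Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:spec}]
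By \ref{V1} we may assume that $H$ is smooth. Let $\eps>0$. Since $Y_0$ is totally disconnected, there is a smooth function $K$ with compact support that is locally constant near $Y_0$ and satisfies $|K-H\circ\phi^1|<\eps$. The closed set
\[Y':=\bigcup_{\theta\in[0,1]}\psi_K^{-\theta}(Y)\]
is the union of $Y_0$ and a set $Y_1'$ that is covered by countably many smooth images of $[0,1]^3$.

We first displace $Y'$. Choose $R$ with $|t|<R$ on $Y'$. Since $s(Y_0)$ is a compact null set, there is a $\kappa\in C_c^\infty(\R)$ with $|\kappa|<\eps$ and $\kappa'=-3R$ on $s(Y_0)$. Consider the time-one map of $\kappa(s)$, followed by a translation by $e\in\C^m$:
\[(z,t,s)\mapsto\big(z+e,\,t-\kappa'(s),\,s\big).\]
This map displaces the part of $Y'$ on each level $s\in s(Y_0)$. The other levels meet only $Y_1'$. Since $2m>6$, this set is displaced for almost every $e$. We take such an $e$ that is very small. By \ref{i:a}, the map then displaces a uniform neighbourhood $O'$ of $Y'$. Cutting off, we see that every compact subset of $O'$ is displaced by a compactly supported Hamiltonian bounded by $2\eps$.

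We choose $\delta>0$ such that each $\psi_K^{-\theta}$, $\theta\in[0,1]$, maps the $3\delta$-neighbourhood of $Y$ into $O'$. Since $\dim Y\le1$, Alexander duality shows that $\R^{2n}\setminus Y$ is connected and has trivial first cohomology. On this set the isotopy is therefore generated by a Hamiltonian $k^\la\circ(\phi^\la)^{-1}$. We normalize $k^\la$ to vanish outside the column. By \ref{i:a} it does not depend on $s$ for $s>1$. We multiply $k^\la$ by a cut-off function that vanishes near $Y$ and does not depend on $s$ for large $s$. The new Hamiltonian has bounded gradient. For a suitable cut-off function its time-one map $\psi$ agrees with $\phi^1$ outside the $\delta$-neighbourhood of $Y$. On any compact set $\psi$ agrees with a compactly supported Hamiltonian diffeomorphism. Hence $c_+(H\circ\psi)=c_+(H)$ by \ref{V2}.

Let $\chi:\R^{2n}\to[0,1]$ be smooth, equal to $1$ on the $\delta$-neighbourhood of $Y$, and equal to $0$ outside the $2\delta$-neighbourhood. We set
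\[K':=K+\chi\cdot(H\circ\psi-K).\]
Then $|K'-H\circ\psi|<\eps$. The isotopy $\psi_K^{-\theta}\psi_{K'}^\theta$ and its inverse are generated by Hamiltonians with compact support in $O'$. Hence $|c_+(K')-c_+(K)|\le4\eps$, by \ref{V2} and \ref{V3}. With \ref{V1} we obtain $|c_+(H\circ\phi^1)-c_+(H)|\le6\eps$. This proves Lemma \ref{lem:spec}.
\end{proof}

The proof of Lemma \ref{lem:infl} uses a parametric version of Hofer's metric. Let $U\subseteq\C^m$ be open.

\begin{defi}[paths and homotopies]
A \emph{path in $U$} is an isotopy $\ga=(\ga^\la)_{\la\in[0,1]}$, $\ga^0=\id$, generated by a Hamiltonian with compact support in $U$. Paths form a group under pointwise composition. We write $\ga_H:=(\psi_H^\la)_\la$.

A \emph{homotopy in $U$} is a smooth family of paths $(f_t)_{t\in[0,1]}$ whose Hamiltonians $K_t^\la$ are supported in a common compact subset of $U$. For fixed $\la$, the isotopy $t\mapsto f^\la_t$ is generated by the function $F_t^\la$ given by
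\begin{equation}\label{eq:FK}
F^0_t=0,\qquad\partial_\la(F^\la_t\circ f_t^\la)=(\partial_tK^\la_t)\circ f_t^\la.
\end{equation}
We call $F$ the \emph{Hamiltonian of the homotopy} and $\sup|F|$ its \emph{height}. We define $d_U(\ga,\ga')$ and $d_U^+(\ga,\ga')$ as the infima of $\sup|F|$ and of $\sup F$ over all homotopies in $U$ from $\ga$ to $\ga'$. We set $\|\ga\|_U:=d_U(\id,\ga)$.
\end{defi}

The usual composition formulas for Hamiltonians give the following rules.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} Both $d_U$ and $d_U^+$ are bi-invariant and satisfy the triangle inequality. Conjugation by $z\mapsto rz$ multiplies them by $r^2$.
\item\label{R2} If $K$ generates $\ga^{-1}\ga'$, then $d_U(\ga,\ga')\le\sup|K|$ and $d_U^+(\ga,\ga')\le\sup K$. In particular, $d_U^+(\ga_G,\ga_F)\le\sup(F-G)$.
\item\label{R3} If $G$ has compact support in $U$, then $d_U\big(\ga,\psi^1_G\ga(\psi_G^1)^{-1}\big)\le2\sup|G|$.
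\item\label{R4} If $\ga_i$ are paths in disjoint open sets $U_i\subseteq U$, then $\|\prod\ga_i\|_U\le\max\|\ga_i\|_{U_i}$.
\end{enumerate}
A homotopy of height $h$ can be run over a $t$-interval of length $l$, stationary near the ends, with height at most $2h/l$. We always concatenate homotopies in this way.

The \emph{suspension} of a family $(f_t)_{t\in\R}$ of maps of $\C^m$, generated by $F$, is the symplectomorphism
\[S(f)(z,t,s):=\big(f_t(z),\,t,\,s+F_t(f_t(z))\big).\]

For $j\in\N$ we fix a smooth function $\chi_j:\C\to[0,1]$ with compact support in $(-1,1)^2$ that equals $1$ on $[-1+2^{-j},1-2^{-j}]^2$. For $q\in\C^m$ we define
\[\Delta_j^q(z):=4^{m(j-1)}\prod_{i=1}^m\chi_j\big(2^j(z_i-q_i)\big).\]
This function is supported in the cube of side $2^{1-j}$ with centre $q$, and $\int\Delta_j^q\to1$ as $j\to\infty$. Let $P'$ be a box with dyadic rational vertices. For large $j$ it is tiled by cubes of side $2^{1-j}$. We denote by $H_j^{P'}$ the average of the $\Delta_j^q$ over their centres $q$. Then $0\le H_j^{P'}\le1/|P'|$, and the maximum is attained on an open set whose measure tends to $|P'|$.

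\begin{prop}[concentration]\label{prop:conc}
Let $m$ be sufficiently large. Let $P\subseteq\C^m$ be an open box, $P'\subseteq P$ a dyadic box, $q\in P$, and $\eps>0$. Then the following holds for all sufficiently large $j$ and all $v\in[0,1]$.
\begin{enumerate}[label=(\roman*)]
\item\label{c:comb} For all $J\ge j$ we have $d_P\big(\ga_{vH_j^{P'}},\ga_{v\Delta_J^q}\big)<\eps$.
\item\label{c:split} Given finitely many distinct points $q_i\in P$ and numbers $v_i\ge0$ with sum $v$, we have $d_P\big(\ga_{v\Delta_j^q},\ga_{\sum v_i\Delta_J^{q_i}}\big)<\eps$ for all sufficiently large $J$.
\end{enumerate}
\end{prop}

This is proved in Section \ref{sec:conc}. For $m=1$ the statement is false, by the Calabi property of link spectral invariants \cite{CHMSS22}.

\begin{proof}[Proof of Lemma \ref{lem:infl}]
A \emph{cell} is a compact box
\[X=A\times[s_0,s_1],\qquad A=P\times[t_0,t_3]\subseteq\C^m\times\R,\]
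together with a \emph{speed} $b\ge0$ and a \emph{mass} $v\in(0,1]$. We set $\ell:=s_1-s_0$ and $\eps:=\ell/10$. The \emph{envelope} of $X$ at time $\la$ is the box
\[A\times\big[s_0+\la b,\ s_1+\ell+\la(b+v/|A|)\big].\]
We construct a tree of cells. Its root, of generation $0$, is $[0,1]^{2n}$ with $b=0$ and $v=1$. The isotopy will lift each cell by $\la b$ and increase its volume by $\la v$.

\medskip\noindent\textbf{Step 1: the bulge of a cell.}
We choose numbers $t_0<t_1<t_2<t_*<t_3$, a point $q\in\Int P$, a dyadic box $P'\subseteq\Int P$, an integer $j$, and a smooth function $\rho\ge0$ with support in $(t_0,t_1)$ and integral $v$. We define
\[h(z,t):=\rho(t)H_j^{P'}(z),\qquad c:=\max h,\qquad y_X:=(q,t_*).\]
We let $P'\times(t_0,t_1)$ almost fill $A$, let $\rho$ equal its maximum on almost the whole interval, and take $j$ large. Then
\begin{equation}\label{eq:c}
c<\frac v{|A|}+\frac\ell2,\qquad v<\Big(c+\frac\ell2\Big)\big|\Int\{h=c\}\big|.
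\end{equation}
By Proposition \ref{prop:conc}\ref{c:comb}, we may also assume that for every $J\ge j$ there is a homotopy in $\Int P$ over $[t_1,t_2]$, of height less than $\eps$, from $\ga_{vH_j^{P'}}$ to $\ga_{v\Delta_J^q}$. We define the \emph{rough image} and the \emph{zone} of $X$ at time $\la$ by
\begin{align*}
R_X^\la&:=\big\{(y,s)\,\big|\,y\in A,\ s_0\le s-\la b\le s_1+\la h(y)\big\},\\
Z_X^\la&:=\tau_{\la b}\big(P\times[t_1,t_3]\times[s_1-\eps,s_1+\eps]\big).
\end{align*}
Both lie in the envelope.

\medskip\noindent\textbf{Step 2: the children of a cell.}
By \eqref{eq:c} there are finitely many disjoint compact boxes $A'\subseteq\Int\{h=c\}$ of total measure $\mathcal A$, such that $v<(c+\ell/2)\mathcal A$. Let $M\in\N$, $0<\ell'\le\ell/(20M)$, and $c':=v/(M\mathcal A)$. For each $A'$ and each $i=0,\dots,M-1$ we define a child of $X$ by
\[A'\times\big[s_0+(3i+1)\ell',\,s_0+(3i+2)\ell'\big],\qquad\text{speed }b+ic',\qquad\text{mass }c'|A'|.\]
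The masses of the children add up to $v$. At each time $\la$ their envelopes are disjoint. Moreover,
\[3M\ell'+\la Mc'<\ell-2\eps+\la c.\]
Hence these envelopes lie in $\Int R_X^\la\cap\{t<t_1\}$, more than $2\eps$ below the top of $R_X^\la$.

We take the boxes $A'$ small, $M$ large, and then $\ell'$ small. In this way we arrange that envelopes of generation $k\ge1$ have diameter less than $2^{-k}$, and that the heights of all children of $X$ add up to at most $\ell/2$. Let $Y_0$ be the set of points that lie in a cell of every generation. It is compact and totally disconnected, and $s(Y_0)$ is a null set.

\medskip\noindent\textbf{Step 3: tubes.}
By induction on the generation we choose a number $r=r_X\in(0,\eps)$ for each cell, such that $\Sigma_X:=[-r,r]^{2n-1}$ satisfies
\[y_X+\Sigma_X\subseteq\Int P\times(t_2,t_3).\]
For the root this is the only condition. Assume that $r_X$ has been chosen. Let $X_1,X_2,\dots$ be the children of $X$, and mark their data with the index $i$. We choose distinct points $e_i\in(-r,r)^{2m}$ on the first real coordinate axis. We also choose disjoint smoothly embedded arcs $a_i:I_i:=[-2\eps_i,1+2\eps]\to\R^{2n}$, such that
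\begin{align*}
a_i(s)&=(y_{X_i},\,s_{1,i}+s)&&\text{for }|s|\le2\eps_i,\\
a_i(1+s)&=\big(y_X+(e_i,0),\,s_1+s\big)&&\text{for }|s|\le2\eps.
\end{align*}
Between these end segments the arcs are to run in $\Int X$ and to avoid the children and the time-$0$ zones of $X$ and of the children.

There is a smooth function $\beta$ on $\R^{2n}$ with $\partial_s\beta>-1$, such that
\[\beta=b\ \text{ on }A\times\{s_0\},\qquad\beta=b+h(y)\ \text{ on }A\times[s_1-2\eps,s_1+2\eps],\]
and such that the corresponding equations hold for each child. Indeed, by \eqref{eq:c} and Step 2, the prescribed values of $s+\beta$ increase along every vertical line. Hence $\beta$ exists locally in $y$, and a partition of unity in $y$ patches the local solutions. The embedding $(y,s)\mapsto(y,s+\la\beta)$ maps $X$ and its children onto their rough images. It moves their zones and the end segments of the arcs by vertical translations. Let $a_i^\la$ be the image of $a_i$ under this embedding.

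Lemma \ref{lem:tube} thickens $a_i^\la$ to a smooth family of symplectic embeddings $\theta_i^\la$ of a neighbourhood of $\Sigma_{X_i}\times I_i$. They are translations over the two end intervals. We choose $r_i<r/4$ so small that the following holds for all $\la$.
\begin{itemize}
\item The cubes $e_i+[-r_i,r_i]^{2m}$ are disjoint and lie in $(-r,r)^{2m}$.
\item The images of the $\theta_i^\la$ are disjoint.
\item Between the end intervals these images lie in $\Int R_X^\la$. There they avoid the rough images of the children and the zones of $X$ and of the children.
\end{itemize}

\medskip\noindent\textbf{Step 4: singular loops.}
By induction on the generation we choose integers $J_X\ge j$, equal for siblings. We require $2^{-J_X}\le2^{-k}r_X$ in generation $k$. By Proposition \ref{prop:conc}\ref{c:split}, we can take them so large that for each cell there is a homotopy in $(-r,r)^{2m}$ over $[-r/2,-r/4]$, of height less than $r$, from
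\[\ga_{v\Delta^0_{J_X}}\qquad\text{to}\qquad\ga_{\sum v_i\Delta^{e_i}_{J_{X_i}}}.\]

We define the \emph{tail} $g_X=(g_t^\la)_{t\in\R}$ of $X$ recursively. For $t\le-r/2$ it is the first of these two paths. On $[-r/2,-r/4]$ it is the homotopy. For $-r/4\le t<0$ it is the product of the tails of the children, translated by the $e_i$. For $t\ge0$ it is the identity. The recursion terminates for each $t<0$, since $r_i<r/4$.

The Hamiltonian $G$ of the tail satisfies $|G|<r$. As $t\to0$, we have $g_t^\la\to\id$ and $G_t^\la\to0$ uniformly. The translated cubes of the descendants of $X$ shrink to a compact, totally disconnected subset $C_X$ of the first axis. The suspensions $S(g_X^\la)$ form an isotopy of homeomorphisms that preserves $\Sigma_X\times\R$. It is smooth and symplectic outside $C_X\times\{0\}\times\R$.

We define the \emph{loop} $f_X=(f_t^\la)_{t\in\R}$ of $X$ as follows. For $t\le t_1$ it is generated by $\la h$. On $[t_1,t_2]$ it is the homotopy from Step 1 with $J=J_X$. For $t\ge t_2$ it is the tail, translated by $y_X$. Its Hamiltonian $F^\la$ equals $\la h$ for $t\le t_1$, and $|F^\la|<\eps$ for $t\ge t_1$. Therefore the set
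\[X^\la:=\big\{(y,s)\,\big|\,y\in A,\ s_0\le s-\la b\le s_1+F^\la(y)\big\}\]
differs from $R_X^\la$ only inside $Z_X^\la$. It lies in the envelope of $X$, and its interior contains the envelopes of the children.

\medskip\noindent\textbf{Step 5: the isotopy.}
Let $T_i:=\theta_i^0(\Sigma_{X_i}\times[0,1])$. For every cell $X$ we prescribe
\begin{equation}\label{eq:presc}
\phi^\la:=\begin{cases}
\tau_{\la b}\circ S(f_X^\la)&\text{near the top face of }X,\\
\tau_{\la b}&\text{near the other faces of }X,\\
\theta_i^\la\circ S(g_{X_i}^\la)\circ(\theta_i^0)^{-1}&\text{near }T_i.
\end{cases}
\end{equation}
These formulas agree where the sets meet. Indeed, $f_X$ is supported in $\Int A$, the $\theta_i^\la$ are translations at their ends, and over the ends of $T_i$ the loops of $X_i$ and $X$ are translates of $g_{X_i}$. By Step 3 and the inequality $r_i<\eps_i$, the sets $T_i^\la:=\phi^\la(T_i)$ are disjoint and lie in $X^\la$. Each of them meets $\partial X^\la\cup\bigcup_kX_k^\la$ only in its two ends. Hence \eqref{eq:presc} is injective on $\partial X\cup\bigcup_i(\partial X_i\cup T_i)$.

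Let $M_X$ be the closure of $X\setminus\bigcup_i(X_i\cup T_i)$. Its boundary is a connected sum of spheres and avoids the singular lines of the suspensions. On a simply connected neighbourhood of $\partial M_X$, formula \eqref{eq:presc} therefore defines a smooth isotopy of symplectic embeddings, starting at the inclusion. Cutting off its Hamiltonian, we extend it to a Hamiltonian isotopy of $\R^{2n}$. We define $\phi^\la$ on $M_X$ to be this extension. By the Jordan--Brouwer theorem it maps $M_X$ onto the closure of $X^\la\setminus\bigcup_i(X_i^\la\cup T_i^\la)$.

Outside the root, we let $\phi^\la$ be the suspension of the loop of the root for $s\ge1$, and the identity for $s\le1$. A point of $Y_0$ is the intersection of a nested sequence of cells $X$. We map it to the intersection of the sets $X^\la$. The diameters of the envelopes tend to $0$, so we obtain an isotopy of homeomorphisms with $\phi^\la(X)=X^\la$ for every cell.

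Let $Y_1$ be the union of all sets $\theta_i^0(C_{X_i}\times\{0\}\times[0,1])$ and of the singular half-lines above the root. The tubes accumulate only at $Y_0$, so $Y:=Y_0\cup Y_1$ is closed. Statements \ref{i:a}, \ref{i:b}, and \ref{i:c} hold by construction.

\begin{claim}\label{cl:vol}
Every cell satisfies $|X^1|=|X|+v$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:vol}]
We have to show that $\int F^1=v$. Let $k$ be large. In $f_X^1$ we replace the tail of each descendant $X'$ of generation $k$ by the flow of $v'\Delta^0_{J_{X'}}$, run backwards over $[-r'/2,-r'/4]$. This yields a smooth loop. By Stokes' theorem for helicity, in the form of Lemma \ref{lem:loop}, its Hamiltonian has integral $0$. This Hamiltonian agrees with $F^1$ outside the translated cubes $\Sigma_{X'}$. Its integral over these cubes is $-\sum v'\int\Delta^0_{J_{X'}}$, which tends to $-v$ as $k\to\infty$. On the same cubes we have $|F^1|<4^{-k}$. Claim \ref{cl:vol} follows.
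\end{proof}

We sum Claim \ref{cl:vol} over the cells of generation $k$ and let $k\to\infty$. This gives $|\phi^1(Y_0)|=|Y_0|+1=1$, which is \ref{i:d}.

To prove \ref{i:e}, we close the loops smoothly, using an extra factor $\C$ with coordinate $\xi+i\eta$. In the next claim the homotopy has compact support only in the variable $z$.

\begin{claim}\label{cl:stable}
Let $X$ be a cell of sufficiently large generation and $H:=v\Delta^0_{J_X}$. There is a smooth homotopy in $(-r,r)^{2m}\times\C$ over $[-r/2,-r/4]$, of height less than $r$, from $\ga_H\times\id_\C$ to the identity, whose generators $K$ in the $\la$-direction satisfy
\begin{equation}\label{eq:growth}
|\partial_\eta K|\le C(1+|\xi|),\qquad|\partial_\xi K|\le C(1+|\xi|)(1+|\eta|).
\end{equation}
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:stable}]
The support of $H$ lies in a ball $B_0$ of radius $\delta:=\sqrt{2m}\,2^{-J_X}$. Let $B_1$ be its translate by a vector of length $4\delta$. Let $\mu_t$ be a cut-off translation from $B_0$ to $B_1$, with Hamiltonian $O(\delta^2)$. Let $\kappa$ be a function that is radial around the centre of $B_1$, equals $1$ near $B_1$, and vanishes near $B_0$. We choose both with support within distance $7\delta$ of $0$. The time-one map of $-\eta\kappa(z)$ is
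\[\Psi(z,\xi,\eta)=\big(\psi_\kappa^{-\eta}(z),\,\xi+\kappa(z),\,\eta\big).\]
Let $\beta_t$ be the isotopy that first runs through $\Psi\mu_t\Psi^{-1}$ and then undoes $\mu$. Its Hamiltonian is $O(\delta^2)$, and its endpoint acts on $B_0\times\C$ by $\xi\mapsto\xi+1$. The flow of $L:=\xi H(z)$ is
\[\alpha^\la(z,\xi,\eta)=\big(\psi_H^{\la\xi}(z),\,\xi,\,\eta+\la H(z)\big).\]
The commutators $\alpha^\la\beta_t\alpha^{-\la}\beta_t^{-1}$ form a homotopy of height $O(\delta^2)$ from the identity to the flow of $\xi H-(\xi-1)H=H$. We run it backwards over $[-r/2,-r/4]$. Since $\delta/r\to0$ as the generation grows, the support and the height are as required.

We have $K=L-L\circ\beta_t^{-1}\circ\alpha^{-\la}$. During the two stages of $\beta$, the function $L\circ\beta_t^{-1}$ has the form
\[(\xi-\kappa(z))\,H\big(\mu_{t'}^{-1}\psi_\kappa^\eta(z)\big)\qquad\text{and}\qquad(\xi-1)\,H\big(\mu_{t'}^{-1}(z)\big).\]
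Since $\kappa$ is radial, $\|d\psi_\kappa^\eta\|\le C(1+|\eta|)$. The derivatives of $\alpha^{-\la}$ in $\xi$ and $\eta$ are bounded. This gives \eqref{eq:growth} and proves Claim \ref{cl:stable}.
\end{proof}

We fix a large $k$. We take the product of all data with $\C$ and replace the tails of generation $k$ by the homotopies of Claim \ref{cl:stable}. The recursion of Step 4 then yields smooth tails and loops for all cells of generation at most $k$, with the same height bounds as before. We define $\Phi$ as follows.
\begin{itemize}
\item Outside the root, and on the tubes of the cells of generation at most $k$, we use the formulas for $\phi^1$ with the new loops and tails.
\item On $M_X\times\C$, for $X$ of generation less than $k$, we use $\phi^1\times\id$.
\item On $X\times\C$, for $X$ of generation $k$, we use $\tau_b\circ\Xi$. Here $\Xi$ is the map of Lemma \ref{lem:roof} for the new loop of $X$, shifted vertically so that it equals the suspension near the top face and the identity near the other faces.
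\end{itemize}
The flow defining $\Xi$ is complete. Indeed, by \eqref{eq:growth} and Gronwall's inequality, first $\xi$ and then $\eta$ stay bounded along a trajectory. The remaining coordinates then stay bounded too.

The loops and tails have changed only over the interiors of the cross-sections of the tubes. Hence these formulas agree near the common boundaries, and the images of the pieces tile $\R^{2n}\times\C$ as in Step 5. Thus $\Phi$ is a symplectomorphism.

The maps $\pr\circ\Phi$ and $\phi^1\circ\pr$ differ only over tubes and over cells of generation $k$. Fix $k_0\ge1$ and let $k\ge k_0$. Over a cell of generation $k_0$, both maps take values in its envelope, so they differ by at most $2^{-k_0}$. Outside these cells there are finitely many tubes and the column above the root. In their coordinates the old and the new suspension differ only over translated cubes $\Sigma_X$ of generation $k$. Both preserve these cubes and change $s$ there by less than $4^{-k}$. On this part the difference therefore tends to $0$ uniformly as $k\to\infty$. This proves \ref{i:e} and completes the proof of Lemma \ref{lem:infl}.
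\end{proof}

\section{Proof of Proposition \ref{prop:conc}}\label{sec:conc}

Let $\Gamma\subseteq\C$ be the union of the boundaries of the four unit squares that tile $[-1,1]^2$. We denote its open $1/N$-neighbourhood by $\Gamma_N$. We set $Q:=(-2,2)^2$ and write $B(R)$ for the open ball of radius $R$ around $0$. Constants $C$ may change from line to line. They depend only on $m$.

\begin{lemma}[thin walls]\label{lem:walls}
Let $m$ be sufficiently large. For every $N\in\N$ and every path $\ga$ in $W_N:=\Gamma_N\times Q^{m-1}$ we have
\[\|\ga\|_{B(CN^2)}\le C\big(N^4+N^{-4m-1}\|\ga\|_{W_N}\big).\]
\end{lemma}

Sikorav's trick alone gives the exponent $-4m$. The additional factor $N^{-1}$ makes the costs summable.

\begin{proof}[Proof of Proposition \ref{prop:conc}]
Applying \ref{R3} to a cut-off translation, we obtain
\begin{equation}\label{eq:move}
d_P\big(\ga_{v\Delta_j^q},\ga_{v\Delta_j^{q'}}\big)\le C2^{-j}|q-q'|
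\end{equation}
for every convex open set $P$ that contains both supports. Let $\alpha:=1/(4m+3)$. We show that for $j\ge2$ and $v\in[0,1]$,
\begin{equation}\label{eq:step}
d_{B(C2^{-\alpha j})}\big(\ga_{v\Delta_j^0},\ga_{v\Delta_{j+1}^0}\big)\le C2^{-\alpha j}.
\end{equation}

We dilate space by $2^j$. The Hamiltonian $v\Delta_j^0$ becomes $\tau\prod_l\chi_j(z_l)$, where $\tau\le4^{(m+1)j}$. Let $\chi'$ be the sum of the translates of $\chi_{j+1}(2\,\cdot)$ to the four unit squares. We define
\[A_i:=\tau\prod_{l\le i}\chi'(z_l)\prod_{l>i}\chi_j(z_l),\qquad N:=\big\lceil2^{(1-\alpha)j/2}\big\rceil<2^j.\]
Outside a compact subset of $\Gamma_N$, the functions $\chi_j$ and $\chi'$ agree and are locally constant. Hence, up to a permutation of the coordinates, $\ga_{A_i}^{-1}\ga_{A_{i-1}}$ is a path in $W_N$ whose Hamiltonian is bounded by $\tau$. We apply Lemma \ref{lem:walls} for $i=1,\dots,m$ and undo the dilation. In a ball of radius $C2^{-j}N^2\le C2^{-\alpha j}$, the paths corresponding to $A_0$ and $A_m$ are then at distance at most
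\[C4^{-j}\big(N^4+N^{-4m-1}4^{(m+1)j}\big)\le C\big(2^{-2\alpha j}+2^{(2m\alpha-(1-\alpha)/2)j}\big)\le C2^{-\alpha j}.\]
The function $A_m$ corresponds to the average of $4^m$ translates of $v\Delta^0_{j+1}$. By Lemma \ref{lem:stack} and \eqref{eq:move}, passing from this average to $v\Delta_{j+1}^0$ costs at most $C4^{-j}$. This proves \eqref{eq:step}.

Summing \eqref{eq:step}, we obtain
\begin{equation}\label{eq:sum}
d_P\big(\ga_{v\Delta_j^q},\ga_{v\Delta_J^q}\big)\le C2^{-\alpha j}
\end{equation}
for all large $j$ and all $J\ge j$. By Lemma \ref{lem:stack} and \eqref{eq:move}, the distance from $\ga_{vH_j^{P'}}$ to $\ga_{v\Delta_j^q}$ is at most $C2^{-j}\diam P$. Together with \eqref{eq:sum} this gives \ref{c:comb}.

For \ref{c:split} we use \eqref{eq:sum}, write $\ga_{v\Delta_J^q}=\prod_i\ga_{v_i\Delta_J^q}$, and move the $i$-th factor to $q_i$. By \eqref{eq:move} the cost of these moves tends to $0$ as $J\to\infty$. For large $J$ the moved factors have disjoint supports. This proves Proposition \ref{prop:conc}.
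\end{proof}

We derive Lemma \ref{lem:walls} from a one-sided estimate in one complex dimension less.

\begin{lemma}[key lemma, one-sided estimate]\label{lem:key}
Let $m$ be sufficiently large. There exist a ball $U\subseteq\C^{m-1}$ and nonnegative functions $G_N\in C_c^\infty(U)$, $N\in\N$, such that $G_N\ge1$ on $\Gamma_N\times Q^{m-2}$ and
\[d_U^+\big(\id,\ga_{N^3G_N}\big)\le CN^2.\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:walls}]
We write the last coordinate of $\C^m$ as $t+is$ and set $W':=\Gamma_N\times Q^{m-2}$. Let $\rho\ge0$ be a smooth function with support in $(-3,3)$ and integral $1$, such that $\rho\ge1/5$ on $[-2,2]$. We define a homotopy in $U$ from the identity to itself. Over $[-3,3]$ its Hamiltonian is $\la N^3\rho(t)G_N$. Over $[3,4]$ it runs backwards through a homotopy provided by Lemma \ref{lem:key}. Its Hamiltonian $F$ satisfies $\inf F>-b$ for some $b\le CN^2$, and $F^1\ge N^3/5$ on $W'\times[-2,2]$.

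Let $V:=U\times(-3,4)$. After a vertical shift, Lemma \ref{lem:roof} gives a symplectomorphism $\Xi$ that maps $\{s<b+2\}$ onto $\{s<b+2+F^1\}$. It is the identity on $\{s\le2\}$ and outside $V\times\R$. With $M:=\lceil N^3/20\rceil$, the map $\Xi^{-1}$ therefore embeds
\[W'\times(-2,2)\times(-2,4M-2)\qquad\text{into}\qquad V_N:=V\times(-2,b+2),\]
and it is the identity on $W_N$. The domain of this embedding is a row of $M$ translates of $W_N$. We apply Lemma \ref{lem:stack} in this row and transport the resulting homotopy by $\Xi^{-1}$. This gives
\[\|\ga\|_{V_N}\le64+20N^{-3}\|\ga\|_{W_N}.\]
The set $V_N$ lies in a box with one side of length $CN^2$ and $2m-1$ sides of length $C$. A cube of side $CN^2$ is tiled by $N^{4m-2}$ translates of this box. A second application of Lemma \ref{lem:stack} gives
\[\|\ga\|_{B(CN^2)}\le CN^4+N^{2-4m}\|\ga\|_{V_N}.\]
Lemma \ref{lem:walls} follows from these two inequalities.
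\end{proof}

\section{Proof of Lemma \ref{lem:key}}\label{sec:key}
\setcounter{claim}{0}

It suffices to treat large $N$. We set $\nu:=m-4$ and use coordinates $(z_0,\dots,z_\nu,w_1,w_2)$ on $\C^{m-1}$. We define
\[a_i:=\pi|z_i|^2,\qquad u:=\pi|w_1|^2,\qquad p:=\pi|w_2|^2-\pi|w_1|^2.\]
A \emph{toric function} is a smooth function of $(a_0,\dots,a_\nu,u,p)$ with compact support in $\{0<u<1<p<2\}$. Toric functions Poisson commute. A Hamiltonian that depends on $(w_1,w_2)$ only through $p$ preserves $u$ and $p$, and it moves $z$ as if $p$ were a constant. We may therefore use isotopies in $z$ that depend smoothly on $p\in[1,2]$.

The functions below may depend on $N$, but their supports lie in a fixed ball. Two functions are \emph{conjugate} if they differ by a Hamiltonian diffeomorphism generated in a fixed ball. The isotopies that we use move the relevant supports within a bounded set that does not depend on $N$. Hence they can be cut off to give such conjugations.

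\begin{defi}[domination]
We write $F\preceq G$ if $d_U^+(\ga_{N^3G},\ga_{N^3F})=O(N^2)$ for some ball $U$. We write $F\sim G$ if $F\preceq G\preceq F$.
\end{defi}

The relation $\preceq$ is transitive. For commuting functions, $F\preceq G$ is equivalent to $F-G\preceq0$. The condition $F\preceq0$ is preserved by sums of commuting functions. It is also preserved by positive constant factors, as one sees by rescaling $\la$ and taking powers. Thus inequalities between toric functions can be manipulated in the usual way.

\begin{claim}[averaging]\label{cl:av}
For each $N$ consider $O(N^2)$ weights $\mu_x\ge0$ with sum $1$. For each $x$ let $F_{x,l}$ be a bounded number of toric functions, and let $F'_{x,l}$ be conjugates of them that commute with each other. Assume that
\[G\le\sum_lF'_{x,l}\quad\text{for every }x,\qquad\sum_{x,l}\mu_xF_{x,l}=F+O(1/N)\quad\text{uniformly}.\]
Then $G\preceq F$. In particular, conjugate toric functions are equivalent.
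\end{claim}

\begin{proof}[Proof of Claim \ref{cl:av}]
Let $V$ be a ball containing all supports. Let $g$ be a fixed Hamiltonian diffeomorphism, generated in a larger ball $U$, that displaces $V$. If $\psi$ is generated in $V$, then $\psi$ and $\psi g\psi^{-1}g^{-1}$ conjugate paths in $V$ in the same way. The second map is generated by a Hamiltonian that is bounded independently of $\psi$. By \ref{R3}, every conjugation therefore moves a path by a bounded $d_U$-distance.

We write $\ga_{N^3G}=\prod_x\ga_{N^3\mu_xG}$. By \ref{R2}, replacing each factor by $\prod_l\ga_{N^3\mu_xF'_{x,l}}$ costs nothing in the required direction. Removing the primes costs $O(N^2)$. The resulting path is generated by $N^3F+O(N^2)$. Claim \ref{cl:av} now follows from \ref{R2}.
\end{proof}

We fix an even smooth function $\rho\ge0$ with support in $[-1,1]$, such that $\sum_{l\in\Z}\rho(x+l)=1$ for all $x$. We use the weights $\mu_x:=\rho(x)/N$, where $x\in\frac1N\Z\cap[-1,1]$. For $c\ge2$ we define the following functions of $a\ge0$:
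\begin{gather*}
D_c(a):=\int_{a-c}^\infty\rho,\qquad T:=D_3-D_2\ge0,\qquad\Theta:=2T-D_2,\\
E:=D_{18}-9D_2,\qquad D:=D_{21}.
\end{gather*}
Thus $D_c$ is the $\rho$-average of the indicator functions of $[0,c+x]$. It equals $1$ on $[0,c-1]$, vanishes on $[c+1,\infty)$, and has integral $c$.

Let $\vartheta\ge0$ be any smooth function with compact support in $(0,1)\times(1,2)$. We write
\[f_0\ot\dots\ot f_\nu:=\vartheta(u,p)\prod_{i=0}^\nu f_i(a_i/p),\qquad R:=D^{\ot(\nu-1)}.\]
Below, $\sigma$ denotes either the function $p$ or a constant in $(0,1]$. The symbol $E_\sigma$ in the $i$-th slot stands for $E(a_i/\sigma)$.

\begin{claim}[periodicity]\label{cl:per}
Let $k\in\N$. In a toric function, a factor $D_c(a_i/(kp))$ may be replaced by $(kcT-\Theta)(a_i/p)$ without changing the $\sim$-class. Here $c\ge2$ and the remaining factor may depend on all variables except $a_i$. In particular, $E$ may be replaced by $8\Theta$.
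\end{claim}

\begin{proof}[Proof of Claim \ref{cl:per}]
Consider the difference $f$ of the two toric functions as a function of $a=a_i/p$. It vanishes on $[0,1]$, and we extend it by $0$ to negative $a$. By the choice of $\rho$ we have $\sum_{l\in\Z}f'(a+l)=0$. Hence $\sum_{l\in\Z}f(a+l)$ is constant. This constant is $\int f=0$. It follows that
\[g(a):=\sum_{l\ge0}f(a-l)\]
is toric and vanishes for $a\le1$. We have $f=g-g(\cdot-1)$, so it suffices to show that $g$ and $g(\cdot-1)$ are conjugate.

For this we use Chekanov's isotopy \cite{Che96,CS16}. The map
\[(z_i,w_1,w_2)\mapsto\Big(\sqrt{|z_i|^2-|w_1|^2}\,\frac{z_i}{|z_i|},\ \frac{z_i}{|z_i|}\,w_1,\ w_2\Big)\]
is a symplectomorphism from $\{|z_i|>|w_1|\}$ to $(\C\setminus\{0\})\times\C^2$. Its domain contains the support of $g$, since there $a_i\ge p>u$. We use it to pull back a unitary isotopy of $\C^2$ from the identity to the swap of the two coordinates. Afterwards we swap $w_1$ and $w_2$ in the original coordinates. The composition sends $(a_i,u,p)$ to $(a_i+p,u,p)$. This proves Claim \ref{cl:per}.
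\end{proof}

The next two claims use a standard fact about the plane. Consider a family of smoothly embedded squares, depending smoothly on a parameter in a compact box. Let $c$ be the area of a member. We can approximate the family from inside and from outside by smooth families of smooth discs of area $c+O(1/N)$. By Moser's theorem with parameters, these discs are the images of round discs under Hamiltonian isotopies that depend smoothly on the parameter and are supported in a fixed disc. We thus obtain two functions with values in $[0,1]$:
\begin{itemize}
\item an \emph{inner function}, supported at distance more than $3/N$ from the complement of the square;
\item an \emph{outer function}, equal to $1$ on the $3/N$-neighbourhood of the square.
\end{itemize}
Each is conjugate to a function of $a=\pi|z|^2$ that agrees with the indicator function of $[0,c]$ for $|a-c|\ge C/N$. We call this function its \emph{radial model}.

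We fix smooth functions $g_N:\C\to[0,1]$ that equal $1$ on $2\Gamma_N$ and are supported in the $3/N$-neighbourhood of $2\Gamma$.

\begin{claim}[planar packing]\label{cl:pack}
We have
\begin{align}
\Theta\ot D\ot R&\preceq21\,\Theta\ot T\ot R,\label{eq:pack1}\\
g_N(z_0/\sqrt\sigma)\ot T\ot R&\preceq E_\sigma\ot T\ot R.\label{eq:pack2}
\end{align}
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:pack}]
Let $x\in[-1,1]$. We cut each of the four squares of $2\Gamma$ into two rectangles of areas $2\pm x$. Along one side of the large square we attach a rectangle of area $2+x$. These nine rectangles tile a rectangle of area $18+x$. Let $q_x$ be the outer function of the latter minus the nine inner functions. These ten terms commute, and $q_x\ge g_N\ge0$. The $\mu_x$-average of the corresponding combination of radial models is $E+O(1/N)$.

Applying Claim \ref{cl:av} to $q_x(z_0/\sqrt\sigma)$, we obtain \eqref{eq:pack2}. We also apply it to
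\[q_x(z_0/\sqrt p)\,q_{x'}(z_1/\sqrt p)\ge0,\]
with weights $\mu_x\mu_{x'}$. This gives $0\preceq E\ot E\ot R$, and hence $0\preceq\Theta\ot\Theta\ot R$ by Claim \ref{cl:per}. Since $D$ may be replaced by $21T-\Theta$, inequality \eqref{eq:pack1} follows. This proves Claim \ref{cl:pack}.
\end{proof}

\begin{claim}[twisted packing]\label{cl:twist}
There is a $k\in\N$, independent of $\nu$, such that
\begin{equation}\label{eq:twist}
\nu\,\frac\sigma p\,E_\sigma\ot T\ot R\preceq(k-1)\,\Theta\ot D\ot R.
\end{equation}
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:twist}]
Let $\mathcal G$ be the group of compactly supported Hamiltonian diffeomorphisms of the disc $\{\pi|z|^2<20\}$. It is contractible, by \cite{Sma59} and Moser's theorem. The kernel of the Calabi homomorphism $\psi_H^1\mapsto\int_0^1\int H_t\,\omega\,dt$ on $\mathcal G$ is a nonabelian simple group \cite{Ban78}.

We regard $E$ as a radial function on this disc. It has integral $0$, so $\psi_E^1$ is a nontrivial element of the kernel. Consider the products of conjugates of $\psi_E^{\pm1}$ in the kernel whose exponents add up to $0$. They form a normal subgroup. It is nontrivial, since $\psi_E^1$ is not central. Hence it contains $\psi_E^{-1}$. We conclude that there are $k\in\N$, signs $\epsilon_j$, and $h_j\in\mathcal G$, such that the functions $H_j:=\epsilon_jE\circ h_j$ satisfy
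\[\psi_{H_k}^1\circ\dots\circ\psi_{H_1}^1=\id,\qquad\sum_{j=1}^k\epsilon_j=1.\]
Let $\rho_j\ge0$ be a smooth function with support in $(j-1,j)$ and integral $1$. The Hamiltonian $\sum_j\rho_j(t)H_j$ generates a loop in $\mathcal G$. We fix a smooth contraction of this loop that is stationary near $t=0$ and $t=k$.

We dilate these data by $\sqrt\sigma$ and let them act simultaneously on $z_1,\dots,z_\nu$. The resulting maps preserve the function
\[\Pi:=\vartheta(u,p)\prod_{i=1}^\nu D(a_i/p),\]
because $D(a/p)=1$ for $a\le20\sigma$. Let $L$ be the Hamiltonian of the resulting loop. For $t\in[j-1,j]$, the change of variables given by $h_j$ turns $L$ into $\epsilon_j\rho_j(t)\Lambda$, where
\[\Lambda:=\sigma\sum_{i=1}^\nu E(a_i/\sigma).\]

We write $z_0=t+is$ and apply Lemma \ref{lem:roof} to the contraction. We obtain a number $b$ and a Hamiltonian diffeomorphism $\Xi$, both independent of $N$. The map $\Xi$ preserves $\Pi$, since its Hamiltonian commutes with $\Pi$. We fix a sufficiently large constant $c$. For $x\in[-1,1]$, the map $\Xi$ sends
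\[\big\{0\le t\le k,\ 0\le s+b\le p(c+x)\big\}\]
onto the union of the $k$ regions
\[\big\{j-1\le t\le j,\ 0\le s+b\le p(c+x)+L\big\}.\]
The first set is a rectangle of area $kp(c+x)$ in the $z_0$-plane. Let $\chi^+$ be its outer function, composed with $\Xi^{-1}$.

After the change of variables given by $h_j$, the $z_0$-slices of the $j$-th region are embedded squares. They depend only on the parameters $(x,p,\Lambda)$ and have area $p(c+x)+\epsilon_j\Lambda$. We take their inner functions. In the planar Hamiltonians that relate them to their radial models, we substitute the function $\Lambda$ for the parameter. The resulting isotopy preserves $a_1,\dots,a_\nu$ and acts on $z_0$ as the planar one does. Changing variables back, we obtain a function $\chi_j^-$ supported in the interior of the $j$-th region.

The $\chi_j^-$ have disjoint supports and commute with $\Pi$, and $\chi^+=1$ near their supports. Hence the terms of
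\[\Pi\chi^+-\sum_j\Pi\chi_j^-\ge0\]
commute. Each of them is conjugate to $\Pi$ times a radial model. By Claim \ref{cl:av},
\[\sum_{j=1}^kD_{c+\epsilon_j\Lambda/p}(a_0/p)\,\Pi\preceq D_c\big(a_0/(kp)\big)\,\Pi.\]
Using Claim \ref{cl:per} and $\sum\epsilon_j=1$, we rewrite this as
\[\Big(\big(kc+\tfrac\Lambda p\big)T-k\Theta\Big)(a_0/p)\,\Pi\preceq(kcT-\Theta)(a_0/p)\,\Pi.\]
Hence $\frac\Lambda p\,T(a_0/p)\,\Pi\preceq(k-1)\,\Theta\ot D\ot R$. Since $E(a/\sigma)D(a/p)=E(a/\sigma)$, the left-hand side is a sum of $\nu$ terms. Each arises from $\frac\sigma pE_\sigma\ot T\ot R$ by permuting the $z_i$, and is therefore conjugate to it. This proves Claim \ref{cl:twist}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
We assume that $8\nu>21(k-1)$. By \eqref{eq:twist} and \eqref{eq:pack1},
\begin{equation}\label{eq:final}
\nu\,\frac\sigma p\,E_\sigma\ot T\ot R\preceq21(k-1)\,\Theta\ot T\ot R.
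\end{equation}
For $\sigma=p$ the left-hand side is equivalent to $8\nu\,\Theta\ot T\ot R$, by Claim \ref{cl:per}. It follows that
\[\Theta\ot T\ot R\preceq0.\]
This holds for every $\vartheta$. We now let $\sigma$ be constant and apply \eqref{eq:final} with $p\vartheta/\sigma$ in place of $\vartheta$. This gives $E_\sigma\ot T\ot R\preceq0$. By \eqref{eq:pack2},
\[g_N(z_0/\sqrt\sigma)\ot T\ot R\preceq0.\]

We fix some $\vartheta\ne0$. The left-hand side is $g_N(z_0/\sqrt\sigma)$ times a fixed nonnegative function on $\C^{m-2}$. That function is bounded below by a positive constant on some open cube. We choose $\sigma$ so small that this cube contains a translate of $2\sqrt\sigma\,Q^{m-2}$. After a translation, a dilation by $1/(2\sqrt\sigma)$, and multiplication by a positive constant, we obtain functions $G_N$ with the required properties. This proves Lemma \ref{lem:key}.
\end{proof}

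\section{Features of the main result that cannot be improved}\label{sec:sharp}

By Proposition \ref{prop:sharp}, the singular set in Theorem \ref{thm:main} cannot have dimension zero, and $\overline w$ cannot be replaced by $w$.

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
\ref{s:dim}: Let $Y$ be the exceptional set. Outside $Y$ the map $\phi$ preserves measure. It therefore suffices to prove that $|\phi(A)|=|A|$ for every compact set $A\subseteq Y$. Since $Y$ is closed and totally disconnected, every neighbourhood of $A$ contains a compact smooth domain $M\supseteq A$ with $\partial M\cap Y=\emptyset$. The map $\phi:\partial M\to\partial\phi(M)$ is a diffeomorphism that preserves the orientations and the restrictions of $\omega$. By Lemma \ref{lem:stokes} we have $|\phi(M)|=|M|$. Shrinking $M$ to $A$ gives the assertion.

\ref{s:w}: For every open ball $B$ we have $w(\phi(B))=w(B)$, and hence $|\phi(B)|\ge|B|$. By Vitali's covering theorem, $|\phi(U)|\ge|U|$ for every open set $U$. The same holds for $\phi^{-1}$. This proves Proposition \ref{prop:sharp}.
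\end{proof}

\appendix

\section{Suspensions, commutators, and tubes}\label{app:tools}

Let $(f_t^\la)$, $t\in\R$, be a smooth family of Hamiltonian isotopies of $\C^m$ with $f_t^0=\id$. Assume that their generators $K_t^\la$ vanish for $t$ outside a compact subset of an open interval $I$. Let $F$ be given by \eqref{eq:FK}, and assume that $\inf F>-b$. We choose a smooth function $\chi:\R\to[0,1]$ that vanishes near $(-\infty,-b]$ and equals $1$ near $[\inf F,\infty)$.

\begin{lemma}[moving a graph]\label{lem:roof}
Assume that the flow of $\chi(s)K_t^\la(z)$, with time variable $\la$, is complete. This holds for example if $K$ and $dK$ are bounded. Then its time-one map $\Xi$ equals $S(f^1)$ near $\{s\ge0\}$. It is the identity where $s\le-b$ or $t\notin I$. For every $c\ge0$ it maps $\{s\le c\}$ onto $\{s\le c+F^1_t(z)\}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:roof}]
By \eqref{eq:FK}, the isotopy $\la\mapsto S(f^\la)$ is generated by $K_t^\la(z)$. Its trajectories starting near $\{s\ge0\}$ stay in the region where $\chi=1$. This proves the first statement. The second holds because the Hamiltonian vanishes near the points in question. The third follows from the first by taking complements.
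\end{proof}

The next lemma is a form of Sikorav's trick \cite{Sik90}. We consider an open set $P\subseteq\C^m$ that is tiled by $M$ translates of an open set $P_1$, in one of two ways.
\begin{itemize}
\item We have $P_1=W\times q$, with $W\subseteq\C^{m-1}$ open and $q$ an open rectangle, and $P$ is the product of $W$ with a row of $M$ rectangles starting with $q$. We set $e:=4|q|$.
\item Both sets are boxes, and $P_1$ lies in a corner of $P$. We set $e:=8m\diam P_1\diam P$.
\end{itemize}

\begin{lemma}[spreading]\label{lem:stack}
Every path $\ga$ in $P_1$ satisfies $\|\ga\|_P\le\|\ga\|_{P_1}/M+e$. If $H\in C_c^\infty(P_1)$ and $\overline H$ is the average of its $M$ translates, then $d_P(\ga_H,\ga_{\overline H})\le e$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:stack}]
Consider the first case. For a path $\beta$ in $P_1$, let $\beta^{(i)}$ be its translate to the $i$-th tile. Given a factorization $\ga=\ga_1\cdots\ga_M$, we set $\beta_i:=\ga_{i+1}\cdots\ga_M$. Then
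\[\prod_{i=1}^M\ga_i^{(i)}=\ga\cdot\prod_{i<M}\beta_i^{(i+1)}\cdot\Big(\prod_{i<M}\beta_i^{(i)}\Big)^{-1}.\]
A cut-off translation inside the union of two adjacent tiles conjugates $\beta_i^{(i)}$ to $\beta_i^{(i+1)}$. Its Hamiltonian is bounded by $|q|$. For odd $i$ these translations have disjoint supports, and likewise for even $i$. By \ref{R1} and \ref{R3},
\[d_P\Big(\ga,\prod_i\ga_i^{(i)}\Big)\le4|q|.\]
Cutting a homotopy of height $h$ from the identity to $\ga$ into $M$ equal pieces, we obtain a factorization with $\|\ga_i\|_{P_1}\le h/M$. The first inequality then follows from \ref{R4}. For the second we take $\ga_i=\ga_{H/M}$.

In the second case we apply the first one in each of the $2m$ coordinate directions.
\end{proof}

\begin{lemma}[tubes]\label{lem:tube}
Let $a^\la:I\to\R^{2n}$, $\la\in[0,1]$, be a smooth family of embeddings of a compact interval. Assume that $(a^\la)'=\partial_s$ on two disjoint closed end intervals of $I$. Then there is a smooth family of symplectic embeddings $\theta^\la$ of a neighbourhood of $\{0\}\times I\subseteq\R^{2n-1}\times\R$, such that $\theta^\la(0,s)=a^\la(s)$ and $\theta^\la$ is a translation over each end interval.
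\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:tube}]
The linear symplectic group acts transitively on nonzero vectors, with connected stabilizer. Hence there is a smooth family of symplectic matrices $R^\la(s)$ that send $\partial_s$ to $(a^\la)'(s)$ and equal the identity on the end intervals. The map
\[(y,s)\mapsto a^\la(s)+R^\la(s)(y,0)\]
is an embedding near $\{0\}\times I$. It is symplectic at the points of this arc, and it is a translation over the end intervals. We correct it by Moser's method, using the primitive obtained by contracting $y$ to $0$. This primitive vanishes along the arc and over the end intervals, so the map does not change there.
\end{proof}

\section{Helicity}\label{app:hel}

Let $n\ge2$. The \emph{helicity} of an exact two-form $d\alpha$ on a closed oriented manifold $N$ of dimension $2n-1$ is the number $\int_N\alpha\wedge(d\alpha)^{n-1}$. It does not depend on the primitive $\alpha$, since the product of a closed one-form with $(d\alpha)^{n-1}$ is exact. The following lemma is the tool on which \cite{GZ22} is based.

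\begin{lemma}[Stokes' theorem for helicity]\label{lem:stokes}
Let $M\subseteq\R^{2n}$ be a compact smooth domain. Then the helicity of $\omega|_{\partial M}$ equals $n!\,|M|$. Consequently, two such domains have the same volume if some diffeomorphism between their boundaries preserves the orientations and the restrictions of $\omega$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:stokes}]
If $d\alpha=\omega$, then $d(\alpha\wedge\omega^{n-1})=\omega^n$. We integrate this over $M$.
\end{proof}

\begin{lemma}[loops enclose no volume]\label{lem:loop}
Let $F\in C_c^\infty(\C^m\times\R)$ generate an isotopy $(f_t)$ with $f_t=\id$ for large $|t|$. Then $\int F=0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:loop}]
Let $A$ be a compact box whose interior contains the support of $F$, and let $b>\sup|F|$. We choose a compact smooth domain $M\subseteq\{s\le0\}$ that contains $A\times[-b,0]$. Replacing the part $A\times\{0\}$ of its boundary by the graph of $F$, we obtain a domain $M'$ of volume $|M|+\int F$. The restriction of $S(f)$ to $A\times\{0\}$ extends by the identity to a diffeomorphism $\partial M\to\partial M'$. It preserves the orientations and the restrictions of $\omega$. By Lemma \ref{lem:stokes} we have $|M'|=|M|$.
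\end{proof}

\end{document}
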